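\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\Om}{\Omega}
\newcommand{\Et}{E^{\mathrm{top}}}
\newcommand{\Eg}{E^{>}}

\begin{document}

\title[Proper almost-homogeneous domains]{Proper almost-homogeneous domains in real Grassmannians and other flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{divisible domain, Grassmannian, flag manifold, symmetric domain, chain of photons}
\subjclass[2020]{53C24, 57N16, 14M15, 22E40, 53C35}

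\begin{abstract}
Real projective space contains many non-symmetric bounded domains with a cocompact group of projective automorphisms. Van Limbeek and Zimmer asked whether other flag manifolds do. We show that real Grassmannians other than projective spaces do not: such a domain is the set of positive planes of an indefinite quadratic form. No convexity, boundary regularity or discreteness is assumed, and cocompactness can be weakened to almost-homogeneity. More generally, we settle the question for all flag manifolds of split real simple groups. For arbitrary real simple groups we show that, outside an explicit list of flag manifolds, there are no such domains at all.
\end{abstract}

\maketitle

\section{Introduction}

A bounded convex domain in an affine chart of $\R\PP^n$ is called divisible if some discrete group of projective transformations acts on it cocompactly. Besides symmetric examples such as the ellipsoid, there are many non-symmetric ones, constructed by Kac--Vinberg, Johnson--Millson, Benoist and Kapovich. See \cite{Be} for a survey. The complex case is different: Frankel \cite{Fr} proved that a bounded convex domain in $\mathbb C^n$ which covers a compact complex manifold is symmetric.

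Van Limbeek and Zimmer \cite{LZ} raised the same question for other flag manifolds, and in particular for real Grassmannians. The expected answer, now often called the van Limbeek--Zimmer conjecture, is that apart from real projective spaces and groups of real rank one, only symmetric domains occur. They proved this for convex divisible domains in $Gr_p(\R^{2p})$. Zimmer \cite{Z} showed that there are no examples in $G/P$ if $G$ is simple and $P$ is not maximal. Galiay \cite{G} proved the conjecture for Shilov boundaries of tube type domains, and Chalumeau--Galiay \cite{CG} proved it for real quadrics, which include $Gr_2(\R^4)$. As far as we know, it has remained open for all other Grassmannians $Gr_p(\R^{p+q})$ with $p,q\ge2$, and for $p\neq q$ even for convex divisible domains.

Our approach comes from a different subject. Building on work of Ng \cite{Ng}, Kim \cite{K} studied CR maps between closed $SU(\ell,m)$-orbits in Grassmannians. The key idea there is to restrict to a homogeneous family of subgrassmannians, to prove rigidity on each member, and to propagate it along chains of overlapping members. We apply this idea to domains instead of maps. In a real Grassmannian the right family consists of the subgrassmannians $Gr_2(\R^4)$. These are quadrics, and the other flag manifolds that matter contain a similar family of quadrics. Projective spaces contain no such family.

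Let $G$ be a connected noncompact simple Lie group with finite center, and let $X=G/P$ be a flag manifold. A domain, that is, a nonempty connected open set $\Om\subset X$, is \emph{proper} if its closure lies in an affine chart (a translate of the open Bruhat cell). It is \emph{almost-homogeneous} if for every $x\in\partial\Om$ there are $g_n\in G$ with $g_n\Om=\Om$, and points $a_n$ in a compact subset of $\Om$, such that $g_na_n\to x$. This holds whenever the stabilizer of $\Om$ acts cocompactly on $\Om$. Replacing $G$ by a finite extension gives the same notion, since a subsequence of $(g_n)$ lies in one coset. We call $\Om$ \emph{symmetric} if each of its points is an isolated fixed point of an involution of $X$ which preserves $\Om$ and is projective in the embedding of \S\ref{prelim}.

\begin{theorem}\label{grass}
Let $p,q\geq2$, and let $\Om\subset Gr_p(\R^{p+q})$ be a proper domain which is almost-homogeneous under $PGL(p+q,\R)$. Then there is a quadratic form of signature $(p,q)$ on $\R^{p+q}$ such that $\Om$ is the set of $p$-planes on which this form is positive definite.
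\end{theorem}

This is a special case of the next theorem. Let $\Delta$ be the set of simple restricted roots of $G$. For a nonempty $\Theta\subset\Delta$, write $X_\Theta=G/P$, where the Levi factor of $P$ has simple roots $\Delta\setminus\Theta$. We number roots as in Bourbaki.

\begin{theorem}\label{main}
Let $G$ be split of type $A$, $D$ or $E$, and let $\alpha\in\Delta$ have coefficient $1$ in the highest root. Assume that $X=X_{\{\alpha\}}$ is not a projective space. Then every proper almost-homogeneous domain in $X$ is symmetric. Any two such domains are equivalent under the group $\widehat G$ of real points of the adjoint group.
\end{theorem}

Besides Grassmannians and split quadrics, this covers the real spinor varieties and the minuscule flag manifolds of $E_{6(6)}$ and $E_{7(7)}$. The next theorem holds for all real forms.

\begin{theorem}\label{none}
If $X_\Theta$ contains a proper almost-homogeneous domain, then $\Theta=\{\alpha\}$, and $\alpha$ has coefficient $1$ in the dominant root of its Weyl group orbit. Thus the restricted root system and $\alpha$ appear in the following table.
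\[
\begin{array}{c|c|c|c|c}
A_n & B_n,\ C_n,\ BC_n & D_n & E_6 & E_7\\ \hline
\text{any} & \alpha_1,\ \alpha_n & \alpha_1,\ \alpha_{n-1},\ \alpha_n & \alpha_1,\ \alpha_6 & \alpha_7
\end{array}
\]
\end{theorem}

The assertion that $\Theta$ is a single root recovers Zimmer's theorem. The rest shows, for example, that there are no such domains when the restricted root system is $E_8$, $F_4$ or $G_2$. There are also none in the closed $SU(\ell,m)$-orbits of isotropic $q$-planes considered in \cite{K} when $1<q<\ell\le m$. Together with \cite{CG} and \cite{G}, the two theorems settle the conjecture for split groups.

\begin{corollary}\label{split}
Let $X$ be a flag manifold of a split real simple group. If $X$ is not a real projective space, then every proper almost-homogeneous domain in $X$ is symmetric.
\end{corollary}

We do not settle the conjecture for all non-split groups. For those in the table, such as the groups acting on quaternionic Grassmannians, we add nothing to \cite{CG,G}.

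Two ingredients besides the strategy of \cite{K} come from earlier work. Limits of automorphisms in a linear representation were used in \cite{LZ,Z}. The splitting of extreme points into two orthogonal families in \S\ref{diamonds} is the idea of \cite{CG}. We cannot simply quote \cite{CG}, because a section of an almost-homogeneous domain has no evident automorphisms. Lemma~\ref{face} is what replaces them.

In \S\ref{prelim} we attach a weight decomposition to each boundary point. In \S\ref{cycles} we study the quadrics in $X$ and prove the propagation lemma. In \S\ref{sections} we prove Theorem~\ref{none} and determine the intersection of $\Om$ with each quadric. The remaining statements are proved in \S\ref{rigid}.

\section{Preliminaries and adapted weights}\label{prelim}

Fix a Cartan subspace $\fa$ with closed positive chamber $\fa^+$, the Weyl group $W$, a minimal parabolic subgroup $B$ and a maximal compact subgroup $K$, so that
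\[
G=K\exp(\fa^+)K=\bigcup_{w\in W}BwB .
\]
For $J\subset\Delta$, let $P_J\supset B$ be the parabolic subgroup whose Levi factor has simple roots $J$.

Let $X=X_\Theta$. After passing to a finite cover of $G$, there is an irreducible real representation $E$ whose highest weight space is a line $\R e$ with stabilizer $P_{\Delta\setminus\Theta}$; see \cite[\S3]{GGKW}. Its highest restricted weight $\omega$ satisfies
\[
\omega(\beta^\vee)>0\quad(\beta\in\Theta),\qquad \omega(\beta^\vee)=0\quad(\beta\in\Delta\setminus\Theta).
\]
If $G$ is split and $\Theta$ is one root, we take the fundamental representation. We identify $X$ with $G[e]\subset\PP(E)$.

Let $X^*\subset\PP(E^*)$ be the orbit of the functional which vanishes on all weight spaces except $\R e$. The affine charts of $X$ are the sets $\{\xi\neq0\}$, $\xi\in X^*$. Since $X^*$ is a connected analytic manifold spanning $E^*$, each of its nonempty open subsets spans $E^*$.

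For a proper domain $\Om$, put
\[
\Om^*=\{\xi\in X^*:\ \xi(x)\ne0\text{ for all }x\in\Om\}.
\]
This set has nonempty interior and is invariant under the stabilizer of $\Om$. It is also closed. Indeed, suppose $\xi(x)=0$ with $x\in\Om$. For $g$ near the identity, $g\xi$ vanishes at $gx\in\Om$, so a neighborhood of $\xi$ misses $\Om^*$.

For $H\in\fa^+\setminus\{0\}$, let $M>m$ be the largest and smallest values of $\nu(H)$ over the weights $\nu$ of $E$. Put
\[
\Et=\bigoplus_{\nu(H)=M}E_\nu,\qquad \Eg=\bigoplus_{\nu(H)>m}E_\nu .
\]
Both subspaces are $B$-invariant.

The centralizer $Z$ of $H$ acts transitively on $X\cap\PP(\Et)$. To see this, write a point of $X$ as $bw[e]$ with $b\in B$. It has a nonzero component of weight $w\omega$. If it lies in $\PP(\Et)$, then $w\omega(H)=M$, so $w\omega$ is conjugate to $\omega$ under the stabilizer of $H$ in $W$. Moreover $B$ acts on $\Et$ through $B\cap Z$.

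\begin{lemma}\label{limit}
Let $\Om$ be proper and almost-homogeneous, and let $x\in\partial\Om$. After moving $\Om$ and $x$ by an element of $G$, there is $H\in\fa^+\setminus\{0\}$ such that:
\begin{enumerate}
\item[(a)] $x\in\PP(\Et)$, and $\overline\Om$ contains a neighborhood of $x$ in $X\cap\PP(\Et)$;
\item[(b)] the annihilator of $\Eg$ is spanned by elements of $\Om^*$. In particular $\Om\cap\PP(\Eg)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g_n$ preserving $\Om$ and $a_n\to a\in\Om$ with $g_na_n\to x$. The sequence $(g_n)$ has no convergent subsequence. Otherwise $g_n^{-1}x\to a$ along it, and so $x\in\Om$.

Write $g_n=k_n\exp(H_n)k_n'$. We may assume that $k_n\to k$, that $k'_n\to k'$, and that $\beta(H_n)$ converges in $[0,\infty]$ for each $\beta\in\Delta$. Define $H$ by $\beta(H)=1$ if this limit is infinite and $\beta(H)=0$ otherwise. Then $H\ne0$.

Every weight is $\omega$ minus a nonnegative combination of simple roots. Hence suitable scalar multiples of $g_n$ converge in $\mathrm{End}(E)$ to
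\[
T=kz\pi k',
\]
where $z\in\exp\fa$ and $\pi$ is the projection to $\Et$ along the other weight spaces. In the same way, scalar multiples of the action of $g_n$ on $E^*$ converge to a map $T'$ whose image is the annihilator of $k\Eg$.

The interior points $\xi$ of $\Om^*$ with $T'\xi\neq0$ form a nonempty open subset of $X^*$, so they span $E^*$. For each of them, $[T'\xi]=\lim g_n\xi\in\Om^*$. This gives (b) for $k^{-1}\Om$.

Next choose $\xi\in\Om^*$ with $\xi\circ T\neq0$. Then $[\xi\circ T]=\lim g_n^{-1}\xi\in\Om^*$, so $Ty\neq0$ for all $y\in\Om$. Therefore $g_ny\to[Ty]\in\overline\Om$ for all $y\in\Om$, and $x=[Ta]$. The map
\[
X\setminus\PP(\ker\pi)\longrightarrow X\cap\PP(\Et),\qquad y\mapsto[\pi y],
\]
is $Z$-equivariant and $Z$ is transitive on its target, so it is open. This gives (a) for $k^{-1}\Om$.
\end{proof}

The proof also shows that $g_na\to x$. So one may take $a_n$ constant in the definition of almost-homogeneity, as is done in \cite{CG,G}.

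For $J\subset\Delta$ put $Y_J=P_J[e]$. Its span $E_J$ is the sum of the weight spaces whose weights lie in $\omega-\operatorname{span}J$, and $Y_J=X\cap\PP(E_J)$. The next lemma puts a translate of $Y_J$ and the data of Lemma~\ref{limit} in standard position at the same time.

\begin{lemma}\label{adapt}
Let $\Om$ be proper and almost-homogeneous, let $Y$ be a $G$-translate of $Y_J$, and let $x\in Y\cap\partial\Om$. After moving $\Om$, $Y$ and $x$ by an element of $G$, we may assume that {\rm(a)} and {\rm(b)} hold for some $H$, and that
\[
x=w[e],\qquad Y=wY_J\qquad\text{for some }w\in W.
\]
\end{lemma}

\begin{proof}
First apply Lemma~\ref{limit}. Since $P_J$ is transitive on $Y_J$, there is $g\in G$ with $x=g[e]$ and $Y=gY_J$. Write $g=bwb'$ with $b,b'\in B$. The element $b'$ fixes $[e]$ and preserves $Y_J$. Now move everything by $b^{-1}$, which preserves $\Et$ and $\Eg$.
\end{proof}

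\section{Quadrics and chains of photons}\label{cycles}

For $\alpha\in\Theta$, the $G$-translates of $Y_{\{\alpha\}}$ are called \emph{photons} of type $\alpha$. They are spheres of positive dimension. The groups $P_{\{\beta\}}$, $\beta\in\Delta$, generate $G$, and those with $\beta\notin\Theta$ fix $[e]$. Hence any two points of $X$ are joined by a chain of photons.

In the rest of this section, $G$ and $X$ are as in Theorem~\ref{main}. Then $E$ is minuscule and photons are projective lines. The root $\alpha$ defines gradings
\[
\g=\g_{-1}\oplus\g_0\oplus\g_1,\qquad E=E_0\oplus E_1\oplus E_2\oplus\cdots,
\]
with $E_0=\R e$ and $E_1=\g_{-1}e\cong\g_{-1}$. The action $\g_1\times E_1\to E_0$ identifies $\g_1$ with $E_1^*$.

The stabilizer of $[e]$ in $\widehat G$ is $L\exp(\g_1)$, where $L$ is the Levi factor. We represent elements of $L$ by linear maps fixing $e$. Then $L$ acts on $E_1$ as a closed subgroup of $GL(E_1)$ which contains all nonzero scalars. The scalar $t$ acts on $E_j$ by $t^j$.

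Let $e_\nu$ denote a vector of weight $\nu$, and put
\[
\cC=Le_{\omega-\alpha}\cup\{0\}\subset E_1 .
\]
This is a closed cone containing all weight vectors of $E_1$, and $\PP(\cC)$ is a flag manifold of $L$. The photons through $[e]$ are the lines $\PP(\R e\oplus\R u)$ with $u\in\cC\setminus\{0\}$.

Choose $J\subset\Delta$ of type $D_{k+1}$, $k\ge2$, in such a way that $\alpha\in J$ corresponds to the vector representation:
\begin{itemize}
\item in type $A$, take $\alpha$ and its two neighbors, so that $k=2$;
\item for $(D_n,\alpha_1)$, take $J=\Delta$;
\item for $(D_n,\alpha_{n-1})$ and $(D_n,\alpha_n)$, take the subdiagram $D_4$;
\item in types $E_6$ and $E_7$, take the subdiagram $D_5$, respectively $D_6$, whose long arm ends at $\alpha$.
\end{itemize}
Then $E_J$ carries a symmetric bilinear form $b$ of signature $(k+1,k+1)$, and $Y_J=\{b=0\}\subset\PP(E_J)$. The weights of $E_J$ form $k+1$ pairs $\{\nu,\nu'\}$, all with the same sum $\nu+\nu'$, and $b$ pairs $e_\nu$ with $e_{\nu'}$.

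We call the translates $X'=X\cap\PP(E')$ of $Y_J$ the \emph{quadrics} of $X$, and we write $b$ for the transported form on $E'$. Every line in a quadric is a photon, since $SO_0(k+1,k+1)$ is transitive on isotropic $2$-planes. The quadrics through $[e]$ are the $L$-translates of $Y_J$. In $Gr_p(\R^{p+q})$, the quadrics are the subgrassmannians $\{x: y\subset x\subset z\}$ with $\dim y=p-2$ and $\dim z=p+2$.

The following fact is standard in incidence geometry. We include a proof.

\begin{lemma}\label{two}
Any two photons through a common point lie in a common quadric.
\end{lemma}

\begin{proof}
Let the point be $[e]$. By the Bruhat decomposition of $L$, we may assume that the photons are given by $e_{\omega-\alpha}$ and $e_{\omega-\beta}$, where the root $\beta$ has $\alpha$-coefficient $1$.

Let $W'$ be generated by the reflections in the simple roots orthogonal to $\alpha$. It fixes $\omega$ and $\alpha$. By \cite[Lemma 1]{ABS}, $W'$ is transitive on the roots having prescribed coefficients at $\alpha$ and at the neighbors of $\alpha$, provided these are not all zero.

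Since $\alpha+\beta$ is not a root, $\beta(\alpha^\vee)\geq0$. So the coefficients of $\beta$ at the neighbors of $\alpha$ have sum at most $2$. In type $A$ there are two neighbors, and each coefficient is $0$ or $1$. In the other types there is one neighbor. In every case, all the possible patterns occur among the roots spanned by $J$. We may therefore assume $\beta\in\operatorname{span}J$, and then both photons lie in $Y_J$.
\end{proof}

\begin{lemma}\label{linear}
Let $\lambda:\cC\to\R$ be linear on every vector subspace of dimension at most $2$ contained in $\cC$. Then $\lambda$ is the restriction of a linear form on $E_1$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of such functions which vanish on the weight vectors. It suffices to prove that $\mathcal F=0$.

Let $N\in\g_0$ be a root vector. Since $E$ is minuscule, $N^2=0$ on $E$, and $N$ sends weight vectors to weight vectors or to zero. For $u\in\cC$ and $t\in\R$ we have $u+tNu=\exp(tN)u\in\cC$. As $\cC$ is a closed cone, it contains the span of $u$ and $Nu$. Hence for $\mu\in\mathcal F$,
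\[
\mu\circ N\in\mathcal F,\qquad \mu\circ\exp(tN)=\mu+t\,\mu\circ N\in\mathcal F .
\]
So $\mathcal F$ is invariant under the group generated by these root subgroups. This group is transitive on $\PP(\cC)$, and therefore $\mathcal F=0$.
\end{proof}

\begin{definition}
Let $X'\subset\PP(E')$ be a quadric. Let $E'=V^+\oplus V^-$ be an orthogonal splitting in which $V^+$ has signature $(1,k)$ and $V^-$ has signature $(k,1)$. Choose one sheet $\mathcal H^\pm$ of each hyperboloid $\{y\in V^\pm: b(y,y)=\pm1\}$. The set
\[
D=\{[y^++y^-]:\ y^\pm\in\mathcal H^\pm\}\subset X'
\]
is called a \emph{diamond}. A domain in $X$ has \emph{diamond sections} if its intersection with every quadric is empty or a diamond.
\end{definition}

A diamond is a copy of the product of two real hyperbolic $k$-spaces. We write $y=y^++y^-$ for the decomposition of any $y\in E'$.

\begin{lemma}\label{cone}
Let $D\subset X'$ be a diamond containing $[e]$. There is a linear form $\lambda$ on $e^\perp\subset E'$ such that, for each isotropic $u\in e^\perp\setminus\R e$, there is $\rho(u)>0$ with
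\begin{equation}\label{interval}
[se+u]\in D\iff|s-\lambda(u)|>\rho(u).
\end{equation}
The kernel of $\lambda$ is $U=\operatorname{span}(e^+,e^-)^\perp$. Moreover, $D$ is determined by its intersections with the lines of $X'$ through $[e]$.
\end{lemma}

\begin{proof}
Put $\kappa=b(e^+,e^+)>0$ and $\lambda(u)=-b(u,e^+)/\kappa$. Then $u=-\lambda(u)e+u_0$ with $u_0\in U$. Let $\sigma$ be $\pm1$ on $V^\pm$. The form $b$ is negative definite on $U\cap V^+$ and positive definite on $U\cap V^-$, and both spaces have dimension $k$. So
\[
\rho(u)^2:=-\frac{b(u_0^+,u_0^+)}{\kappa}=-\frac{b(u_0,\sigma u_0)}{2\kappa}>0 .
\]
For $y=se+u$ we get
\[
b(y^+,y^+)=\kappa\big((s-\lambda(u))^2-\rho(u)^2\big).
\]
When this is positive, $y^+$ and $y^-$ lie in the same half-cones as $(s-\lambda(u))e^+$ and $(s-\lambda(u))e^-$. This proves \eqref{interval}.

Suppose two diamonds give the same $\lambda$ and $\rho$. Isotropic vectors span $e^\perp$, so the two diamonds have the same $U$. A quadratic form on $U$ which vanishes on the null cone is a multiple of $b$. Hence $\sigma_1/\kappa_1-\sigma_2/\kappa_2$ is a scalar on $U$. Its trace is zero, so $\kappa_1=\kappa_2$ and $\sigma_1=\sigma_2$ on $U$.

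Finally, $e^+$ is the unique vector of the hyperbolic plane $U^\perp$ with $b(e^+,e)=b(e^+,e^+)=\kappa$. So the two splittings agree. Both diamonds contain $[e]$, and hence they are equal.
\end{proof}

We can now propagate along chains.

\begin{proposition}\label{chain}
Let $\Om_1,\Om_2\subset X$ be domains with diamond sections, and let $x_0\in\Om_1\cap\Om_2$. If $\Om_1$ and $\Om_2$ have the same intersection with every photon through $x_0$, then $\Om_1=\Om_2$.
\end{proposition}

\begin{proof}
Let $A$ be the set of points of $\Om_1\cap\Om_2$ which have the property assumed for $x_0$. Let $x\in A$, and let $x'\in\Om_1$ lie on a photon $\ell$ through $x$. Then $x'\in\Om_2$.

Let $\ell'$ be any photon through $x'$. By Lemma~\ref{two}, $\ell$ and $\ell'$ lie in a quadric $X'$. The diamonds $\Om_1\cap X'$ and $\Om_2\cap X'$ agree on all lines of $X'$ through $x$, so they are equal by Lemma~\ref{cone}. In particular they agree on $\ell'$. Thus $x'\in A$.

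In a chart $\g_{-1}\ni v\mapsto g\exp(v)[e]$, the lines parallel to root vectors lie in photons. So any two points of a small coordinate box are joined by a chain of photons with vertices in the box. Since $\Om_1$ is connected, it follows that $\Om_1\subset A\subset\Om_2$. The reverse inclusion follows by symmetry.
\end{proof}

\section{Sections of an almost-homogeneous domain}\label{sections}

Throughout this section $\Om\subset X$ is proper and almost-homogeneous.

\subsection{Determination of $\Theta$}
Here $G$ and $X=X_\Theta$ are arbitrary.

\begin{proof}[Proof of Theorem~\ref{none}]
We have $\Om\neq X$, and $X$ is connected by chains of photons. So some photon $Y$, of type $\alpha\in\Theta$ say, meets both $\Om$ and its complement. Since $Y$ is connected, it contains a point $x\in\partial\Om$. Apply Lemma~\ref{adapt} with $J=\{\alpha\}$, and put $H_1=w^{-1}H$.

By (a), $\omega$ maximizes $\nu(H_1)$ among the weights $\nu$ of $E$. By (b), $Y\not\subset\PP(\Eg)$, so some weight of $E_{\{\alpha\}}$ minimizes $\nu(H_1)$. The weights of $E_{\{\alpha\}}$ lie on the segment from $\omega$ to $s_\alpha\omega$. Therefore $\alpha(H_1)>0$, and $s_\alpha\omega$ is a minimizer.

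For every weight $\nu$ we thus have
\[
\nu(H_1)\le\omega(H_1),\qquad \nu(s_\alpha H_1)\geq\omega(s_\alpha H_1).
\]
Subtracting, and using $H_1-s_\alpha H_1=\alpha(H_1)\alpha^\vee$, we obtain $\nu(\alpha^\vee)\le\omega(\alpha^\vee)$. Taking $\nu\in W\omega$ gives
\[
\omega(\gamma^\vee)\le\omega(\alpha^\vee)\qquad\text{for all }\gamma\in W\alpha .
\]

Let $\gamma=\sum_{\beta\in\Delta}n_\beta\beta$ be the dominant root in $W\alpha$. All $n_\beta$ are positive integers, because the root system is irreducible. Since $|\gamma|=|\alpha|$, the last inequality reads
\[
\sum_{\beta\in\Theta}n_\beta\frac{|\beta|^2}{|\alpha|^2}\,\omega(\beta^\vee)\le\omega(\alpha^\vee).
\]
All terms on the left are positive, so $\Theta=\{\alpha\}$ and $n_\alpha=1$. The table is read off from the highest long root and the highest short root of each reduced system. The system $BC_n$ has the same simple roots and Weyl group as $B_n$.
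\end{proof}

\subsection{Determination of the faces}
From now on $G$ and $X$ are as in Theorem~\ref{main}. Fix a quadric $X'\subset\PP(E')$ which meets $\Om$.

\begin{lemma}\label{face}
For each $x\in X'\cap\partial\Om$ there is a totally isotropic subspace $S\subset E'$ containing $x$ such that:
\begin{enumerate}
\item[(i)] $\overline\Om$ contains a neighborhood of $x$ in $\PP(S)$;
\item[(ii)] $S$ is spanned by vectors $\eta$ for which $b(\cdot,\eta)$ is the restriction to $E'$ of an element of $\Om^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{adapt} we may assume that (a) and (b) hold, that $x=w[e]$, and that $E'=wE_J$. Then $E'$ is spanned by weight vectors. Its weights form pairs $\{\nu,\nu'\}$, and $c=\nu(H)+\nu'(H)$ is the same for all pairs.

By (a), one of these weights takes the value $M$ at $H$. Its partner takes a value at least $m$, so $c\ge M+m$. Since $X'$ meets $\Om$, (b) shows that one of the weights takes the value $m$. Its partner takes a value at most $M$, so $c\le M+m$. Thus $c=M+m$, and
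\[
\nu(H)=M\iff\nu'(H)=m .
\]

Put $S=E'\cap\Et$. Then $S^\perp=E'\cap\Eg$, which contains $S$. So $S$ is totally isotropic, and $\PP(S)\subset X\cap\PP(\Et)$. Now (i) follows from (a).

Restriction to $E'$ maps the annihilator of $\Eg$ onto the annihilator of $S^\perp$ in $(E')^*$, which is $b(\cdot,S)$. So (ii) follows from (b).
\end{proof}

\subsection{Determination of $\Om\cap X'$}\label{diamonds}

\begin{proposition}\label{section}
$\Om\cap X'$ is a diamond.
\end{proposition}

\begin{proof}
Choose $\xi_0\in X^*$ without zeros on $\overline\Om$, and identify $\overline\Om$ with its lift to the affine hyperplane $\{\xi_0=1\}\subset E$. Since $\Om$ is connected, each $\xi\in\Om^*$ has a constant strict sign on $\Om$, and the same weak sign on $\overline\Om$.

Let $\Lambda=\overline\Om\cap X'$, and let $C\subset E'$ be the convex cone generated by $\Lambda$. It is closed and contains no line. It spans $E'$, because $\Om\cap X'$ is open in $X'$. It is generated by the extreme points of the convex hull of $\Lambda$, and these belong to $\Lambda$.

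Let $y$ be such an extreme point. There is a line of $X'$ through $y$, so $y\notin\Om$. Apply Lemma~\ref{face} at $y$. By (i) and extremality, $S=\R y$. By (ii), $b(\cdot,y)$ has a constant strict sign on $\Om\cap X'$ and the same weak sign on $C$. Divide the extreme points into two sets $\mathcal E^+$ and $\mathcal E^-$ according to this sign.

If $y\in\mathcal E^+$ and $y'\in\mathcal E^-$, then $b(y,y')$ is both nonnegative and nonpositive. So the spans $V^\pm$ of $\mathcal E^\pm$ are orthogonal. Together they span the nondegenerate space $E'$. Hence
\[
E'=V^+\oplus V^-,\qquad C=C^+\oplus C^-,
\]
where $C^\pm$ is the convex cone generated by $\mathcal E^\pm$.

We claim that for $x\in\Lambda$,
\begin{equation}\label{dich}
b(x^+,x^+)>0\ \text{ if }x\in\Om,\qquad b(x^+,x^+)=0\ \text{ if }x\in\partial\Om .
\end{equation}
First let $x\in\Om$. Then $\pm b(x^\pm,x^\pm)=\pm b(x,x^\pm)\ge0$, with equality only if $x^\pm=0$. We have $b(x^+,x^+)+b(x^-,x^-)=0$ and $x\neq0$, so both inequalities are strict.

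Next let $x\in\partial\Om$, and take $S$ and $\eta$ as in Lemma~\ref{face}. Changing the sign of $\eta$ if necessary, we have $b(\cdot,\eta)\ge0$ on $C$. The nonnegative numbers $b(x^+,\eta)$ and $b(x^-,\eta)$ have sum $b(x,\eta)=0$, so both vanish. These vectors $\eta$ span $S$, and $x\in S$. Therefore $b(x^+,x^+)=b(x^+,x)=0$. This proves \eqref{dich}.

By \eqref{dich}, the set $\R_{>0}\cdot(\Om\cap X')$ is open and closed in
\[
\{y\in E': b(y^+,y^+)=-b(y^-,y^-)>0\}\cong\R_{>0}\times Q^+\times Q^-,
\]
where $Q^\pm=\{y\in V^\pm:b(y,y)=\pm1\}$. So it is a union of components of this product, and $C^\pm$ contains a component of $Q^\pm$.

If $V^+$ had positive index at least $2$, then $Q^+$ would be connected and invariant under $y\mapsto-y$. This is impossible, since $C^+$ contains no line. So $V^+$ has positive index $1$, and likewise $V^-$ has negative index $1$. Their signatures are therefore $(1,k)$ and $(k,1)$. Finally, $C^\pm$ contains only one of the two sheets of $Q^\pm$. Hence $\Om\cap X'$ is a single diamond.
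\end{proof}

\section{Symmetries and the proof of the theorems}\label{rigid}

Let $X$ be as in Theorem~\ref{main}, and let $\Om\subset X$ be proper and almost-homogeneous. By Proposition~\ref{section}, $\Om$ has diamond sections, and so do all its $\widehat G$-translates.

Suppose $[e]\in\Om$. Every photon lies in a quadric. So Lemma~\ref{cone} gives functions $\lambda$ and $\rho$ on $\cC\setminus\{0\}$ such that
\[
[se+u]\in\Om\iff|s-\lambda(u)|>\rho(u).
\]
They satisfy $\lambda(tu)=t\lambda(u)$ and $\rho(tu)=|t|\rho(u)$. We put $\lambda(0)=0$, and we call $\Om$ \emph{centered} if $\lambda=0$.

\begin{lemma}\label{center}
There is a unique $\eta\in\g_1$ such that $\exp(\eta)\Om$ is centered.
\end{lemma}

\begin{proof}
Suppose that $u,u'$ span a plane contained in $\cC$. By Lemma~\ref{two}, the two corresponding photons lie in a quadric $X'=X\cap\PP(E')$. This quadric then contains all the photons given by vectors of the plane. By Lemma~\ref{cone}, $\lambda$ is linear on the plane. By Lemma~\ref{linear}, $\lambda$ extends to a linear form on $E_1$.

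For $\eta\in\g_1\cong E_1^*$ we have
\[
\exp(\eta)(se+u)=(s+\eta(u))e+u .
\]
So $\exp(\eta)$ replaces $\lambda$ by $\lambda+\eta$. Since $\cC$ spans $E_1$, the only choice is $\eta=-\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $x\in\Om$. Move $x$ to $[e]$ and center $\Om$. Let $\tau\in L$ act on $E_j$ by $(-1)^j$. In the chart $\g_{-1}$ it is the map $v\mapsto-v$, so $[e]$ is an isolated fixed point of $\tau$.

Since $\rho(-u)=\rho(u)$, the domains $\Om$ and $\tau\Om$ agree on all photons through $[e]$. By Proposition~\ref{chain}, $\tau\Om=\Om$. Transporting $\tau$ back, we obtain an involution $\tau_x\in\widehat G$ which preserves the original domain and has $x$ as an isolated fixed point. Thus $\Om$ is symmetric.

It remains to prove uniqueness. Let $\Om$ be centered, and let $\Gamma_0$ be the subgroup of $\widehat G$ which preserves $\Om$ and fixes $[e]$. By the uniqueness in Lemma~\ref{center}, $\Gamma_0\subset L$. Hence $\Gamma_0$ preserves $\rho$.

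\emph{The group $\Gamma_0$ is relatively compact.} Fix a norm on $E_1$. Since $\Om$ contains a neighborhood of $[e]$, we have $\rho(u)\le c|u|$ for some constant $c$. If $\xi\in\Om^*$ is normalized by $\xi(e)=1$, then it vanishes at $-\xi(u)e+u$, so $|\xi(u)|\le\rho(u)$. As $\Om^*$ spans $E^*$, we get $\rho(u)\geq c'|u|$ for some $c'>0$. Since $\cC$ spans $E_1$, the group $\Gamma_0$ is bounded in $GL(E_1)$.

\emph{The group $\Gamma_0$ is transitive on $\PP(\cC)$.} Let $X'\subset\PP(E')$ be a quadric through $[e]$, and let $D=\Om\cap X'$. The space $E'$ is graded, with pieces $\R e$, $E'\cap E_1$ and a line in $E_2$. Since $\Om$ is centered, the space $U$ of Lemma~\ref{cone} equals $E'\cap E_1$. So $\tau$ preserves $E'$, and it acts by $-1$ on $U$ and by $1$ on $\operatorname{span}(e^+,e^-)$. In other words, $\tau$ induces the geodesic symmetry of $D$ at $[e]$.

In the same way, $\tau_x$ preserves $X'$ and induces the geodesic symmetry of $D$ at $x$, for every $x\in D$. The group generated by these symmetries contains $SO_0(V^+)\times SO_0(V^-)$. The stabilizer of $[e]$ in this product is $SO(k)\times SO(k)$. It is transitive on the lines of $X'$ through $[e]$, because $k\geq2$. By Lemma~\ref{two}, $\Gamma_0$ is transitive on all photons through $[e]$.

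Now fix a maximal compact subgroup $K_L\subset L$ and a $K_L$-invariant Euclidean norm on $E_1$. After moving $\Om$ by an element of $L$, we may assume that $\Gamma_0\subset K_L$. Then $\rho(u)/|u|$ is a $\Gamma_0$-invariant function on $\PP(\cC)$, so it is constant. After applying a scalar in $L$, we have $\lambda=0$ and $\rho(u)=|u|$. By Proposition~\ref{chain}, at most one domain with diamond sections has these data. So any two proper almost-homogeneous domains are $\widehat G$-equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grass}]
Here $\widehat G=PGL(p+q,\R)$. The positive $p$-planes of a form of signature $(p,q)$ form a domain on which $SO_0(p,q)$ acts transitively. It is proper, since every plane in its closure is transverse to a fixed negative definite $q$-plane. By Theorem~\ref{main}, $\Om$ is a translate of this domain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{split}]
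Suppose that $X$ contains a proper almost-homogeneous domain. By Theorem~\ref{none}, $X=X_{\{\alpha\}}$ with $\alpha$ as in the table. Types $A$, $D$ and $E$ are covered by Theorem~\ref{main}. The pairs $(C_n,\alpha_1)$ and $(B_2,\alpha_2)$ give projective spaces. Three cases remain.

For $(B_n,\alpha_1)$, $X$ is the quadric of a form of signature $(n,n+1)$. By \cite{CG}, a proper almost-homogeneous domain in it is a diamond, that is, a product of two real hyperbolic spaces embedded as in \S\ref{cycles}. It is therefore symmetric.

For $(C_n,\alpha_n)$, $X$ is the Lagrangian Grassmannian. By \cite{G}, a proper almost-homogeneous domain in it is equivalent to the cone of positive definite matrices in an affine chart. This cone is symmetric.

For $(B_n,\alpha_n)$ with $n\ge3$, the spin representation of $Spin(n,n+1)$ is the restriction of a half-spin representation of $Spin(n+1,n+1)$. The two groups have the same orbits $X\subset\PP(E)$ and $X^*\subset\PP(E^*)$. So the domain is also proper and almost-homogeneous for the larger group, and Theorem~\ref{main} applies.
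\end{proof}

\end{document}
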